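\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathpazo}
\usepackage[hidelinks]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\x}{{\boldsymbol x}}
\newcommand{\y}{{\boldsymbol y}}
\newcommand{\z}{{\boldsymbol z}}
\newcommand{\g}{{\boldsymbol g}}
\newcommand{\h}{{\boldsymbol h}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\str}{\mathsf{str}}
\newcommand{\brk}{\mathsf{brk}}
\newcommand{\prk}{\mathsf{prk}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\SPSP}[2]{\Sigma^{[#1]}\Pi\Sigma\Pi^{[#2]}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
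\newtheorem*{remark}{Remark}

\title{Identity testing for bounded top-fanin depth-4 circuits:\\ taking the bottom fanin out of the exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $\SPSP{k}{\delta}$ circuit computes $\sum_{i=1}^k\prod_j g_{ij}$, where each $g_{ij}$ has degree at most $\delta$ and is given by its monomials. Dutta, Dwivedi and Saxena (CCC 2021) gave a blackbox identity test for such circuits of size $s$ that runs in time $s^{O(\delta^2k\log s)}$. Polynomial-time tests have since appeared for $k=3$ and for $\delta=2$.

In characteristic zero we construct, for all $k$ and $\delta$, a hitting set of size $c(k,\delta)\cdot s^{k+10}$, where $c$ is computable. The exponent does \emph{not} depend on the bottom fanin, and it is within an additive constant of the best exponent known for depth-3 circuits. In particular, for fixed $k$ the test remains polynomial-time when $\delta$ grows slowly with $s$. The main ingredient is a \emph{rank condenser for sparse tensors} whose seed length is $O(\log s)$ whatever the order of the tensor.
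\end{abstract}

\section{Introduction: PIT and the bottom fanin}

Polynomial Identity Testing (PIT) asks whether an algebraic circuit computes the zero polynomial. A \emph{whitebox} test may read the circuit. A \emph{blackbox} test may only evaluate it, and so amounts to a hitting set. Evaluation at a random point solves the problem, and the challenge is to do without randomness. By the depth reduction of Agrawal and Vinay \cite{AV08}, depth four already carries most of this difficulty.

The depth-4 circuits studied most are those with top fanin $k$ and bottom fanin $\delta$, written $\SPSP{k}{\delta}$. Dutta, Dwivedi and Saxena \cite{DDS21} tested them in quasipolynomial time, and asked for polynomial time. Behind that question lies the harder one of unrestricted bottom fanin. A polynomial-time test for constant $\delta$ says little about it if the exponent grows with $\delta$. Such growth is natural, since a factor of degree $\delta$ has about $n^\delta$ possible monomials. However, a circuit of size $s$ uses at most $s$ of them. We show that the exponent need not grow.
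\begin{quote}\itshape
Blackbox PIT for $\SPSP{k}{\delta}$ circuits takes time $s^{k+O(1)}$, up to a factor depending only on $k$ and $\delta$.
\end{quote}

\subsection{Main results: one exponent for every bottom fanin}

All fields in this paper have characteristic zero. The size $s$ of a circuit bounds the number $n$ of variables, the sparsity of each bottom polynomial, and the degree $d$ of each product gate.

\begin{theorem}[Blackbox depth-4 PIT]\label{thm:main}
There is a computable function $c$ such that $\SPSP{k}{\delta}$ circuits with parameters $n,s,d$ have a hitting set in $\Q^n$ of size $c(k,\delta)\,n\,s^9d^k$. It can be constructed in time $c(k,\delta)\,s^{O(1)}d^k$, where the $O(1)$ is an absolute constant.
\end{theorem}

\begin{remark}~
\begin{enumerate}
\item For every fixed $k,\delta$, this improves the bound $s^{O(\delta^2k\log s)}$ of \cite[Theorem 1.2(b)]{DDS21} to $O(s^{k+10})$. For fixed $k$, the time stays $s^{k+O(1)}$ for all $\delta$ up to an unbounded function of $s$.
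\item The top fanin enters the exponent only through $d^k$. The best hitting set known for $\delta=1$ has the same factor \cite{SS12}.
\item As in \cite{DDS21}, the result extends to any number of product gates of bounded transcendence degree (Theorem~\ref{thm:faithful}).
\item We do \emph{not} reach unrestricted bottom fanin. Our bound on $c$ is of Ackermann type, so \cite{DDS21} remains better when, say, $\delta=\log s$. We also do not treat their other model, with sums of univariates at the bottom.
\end{enumerate}
\end{remark}

Theorem~\ref{thm:main} rests on a hitting set for bounded expressions in sparse polynomials.

\begin{theorem}[PIT for few sparse polynomials]\label{thm:core}
There is a computable function $c'$ with the following property. Consider the polynomials $C(f_1,\dots,f_B)$, where $\deg C\le B$ and the $f_i$ are polynomials in $n\le s$ variables, of degree at most $\delta$ and sparsity at most $s$. They have a hitting set in $\Q^n$ of size $c'(B,\delta)\,s^9$, constructible in time $c'(B,\delta)\,s^{O(1)}$.
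\end{theorem}

\begin{remark}
Such a polynomial can have about $s^B$ monomials, so sparse PIT \cite{KS01} only gives $s^{O(B)}$. Applied to the minors of the Jacobian, Theorem~\ref{thm:core} shows that testing the algebraic independence of $B$ sparse polynomials of degree $\delta$ is fixed-parameter tractable in $(B,\delta)$.
\end{remark}

\subsection{Prior works on related models}

Saxena and Seshadhri \cite{SS12} gave the best known blackbox test for depth 3 and top fanin $k$. Beecken, Mittmann and Saxena \cite{BMS13} introduced faithful homomorphisms and reduced the depth-4 problem to a rank bound for identities. The Jacobian method of Agrawal, Saha, Saptharishi and Saxena \cite{ASSS16} and Forbes's test for sums of powers \cite{For15} are the ingredients of the blackbox result in \cite{DDS21}.

Polynomial-time tests then came from non-linear Sylvester--Gallai theorems. Peleg and Shpilka \cite{PS21} settled $k=3$, $\delta=2$. Garg, Oliveira and Sengupta \cite{GOS25} settled $k=3$ for every constant $\delta$; Guo and Wang \cite{GW25}, together with Guo \cite{Guo26}, gave another proof by normalization. Garg, Oliveira, Sengupta, Shalmon and Shpilka \cite{GOSSS26} settled $\delta=2$ for every constant $k$. For sparse factors of bounded individual degree, Bisht and Volkovich \cite{BV22} handled $k=2$. There has also been recent progress on sums of powers \cite{BLM26,KST26}.

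\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{lll}
Model & Time & Ref.\\\hline
$\Sigma^{[k]}\Pi\Sigma$ & $\poly(n,d,k)\,d^k$ & \cite{SS12}\\
$\SPSP{k}{\delta}$ & $s^{O(\delta^2k\log s)}$ & \cite{DDS21}\\
$\SPSP{3}{2}$ & $\poly(s)$ & \cite{PS21}\\
$\SPSP{3}{\delta}$ & $s^{O_\delta(1)}$ & \cite{GOS25,GW25,Guo26}\\
$\SPSP{k}{2}$ & $s^{O_k(1)}$ & \cite{GOSSS26}\\
$\SPSP{k}{\delta}$ & $c(k,\delta)\,s^{O(1)}d^k$ & This work
\end{tabular}
\caption{Blackbox PIT for bounded top fanin}
\end{table}

\noindent\textbf{Limitations of known techniques.} The rank-bound approach pays for the rank in the exponent. Resultants and annihilators of sparse polynomials have sparsity $s^{e}$, with $e$ growing in $\delta$. The Jacobian method of \cite{DDS21} ends in Forbes's test, whose exponent is proportional to $\delta$. Thus each of these routes leaves $\delta$ in the exponent.

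\subsection{Techniques and motivation}

\subsubsection{Paying for each direction out of the sparsity}
Ananyan and Hochster \cite{AH20} showed that a few forms of bounded degree lie in an algebra generated by a few forms of high \emph{strength}, and that such forms are algebraically independent. Their ideas entered the study of depth 4 through the work of Oliveira and Sengupta \cite{OS24}. We first show that the generators can be taken sparse. A closely related statement, that a form of low strength is a polynomial in few of its derivatives, is due to Bik, Draisma, Lampert and Ziegler \cite{BDLZ25}.

It remains to find a small subspace on which a sparse form keeps its high strength. We view the form as a tensor and shrink its directions one at a time with a Wronskian rank condenser \cite{GR08,GK16}. Done naively, each direction costs a factor $\poly(n)$, for a total of $n^{O(\delta)}$.

Instead we amortize. Consider the lines of the tensor in the current direction. If the lines with few nonzero entries already witness high strength, a cheap condenser suffices. Otherwise we buy an expensive one, but then the strength is due to the heavy lines. There are few of those, so the next direction faces a much sparser problem. The total cost is $\poly(s)$. The difficulty is that the light lines do not disappear, and are only \emph{locally} consistent with low strength. Definition~\ref{def:simple} is designed to carry this weaker information through the induction.

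\subsubsection{Valuations see few factors}
To pass from Theorem~\ref{thm:core} to unbounded products, we use faithful homomorphisms \cite{BMS13,ASSS16}, as \cite{DDS21} does. We certify algebraic independence of the product gates by a valuation, in the spirit of Bieri and Groves \cite{BG84}. Like the logarithmic derivative, a valuation turns products into sums. Moreover, it is determined up to boundedly many choices by boundedly many factors. So it survives any substitution that preserves bounded expressions in the coefficients of the factors.

\section{Preliminaries}

Our hitting sets have rational coordinates, so we may assume that $\F$ is algebraically closed. A quantity is \emph{bounded} if it is at most a computable function of the parameters other than $n,s,d$. From now on $O(\cdot)$ hides bounded factors. All exponents of $s$ are absolute.

\subsection{Notations and definitions}

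\begin{itemize}
\item \textbf{Forms.} A form is a homogeneous polynomial of positive degree; the zero polynomial is a form of every degree. A \emph{combination} of a list of forms is a linear combination, with coefficients not all zero, of members of one common degree. For a matrix $A$, we write $f\circ A$ for $f(A\z)$.

\item \textbf{Strength and Birch rank.} The strength $\str(f)$ of a form is the least $R$ such that $f=\sum_{i=1}^Ra_ib_i$ with forms $a_i,b_i$ of lower degree. The Birch rank $\brk(f)$ is the codimension of $\{\nabla f=0\}$. Both are $0$ for $f=0$, and $\infty$ for a nonzero linear form. Strength is subadditive, and $\str(f\circ A)\le\str(f)$.

\item \textbf{Partition rank} \cite{Nas20}. A tensor of order $j$ is a function $T:I_1\times\dots\times I_j\to\F$ on a product of finite sets. Its partition rank $\prk(T)$ is the least number of terms in an expression of $T$ as a sum of products of two tensors on complementary nonempty sets of directions. It is $\infty$ for a nonzero tensor of order $1$. It is subadditive, and does not increase when a linear map is applied in one direction.

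\item \textbf{Boxes and lines.} A box is a set $H_1\times\dots\times H_j$ with $H_i\subseteq I_i$. Its sides are the numbers $|H_i|$. A line in direction $i$ is obtained by fixing all indices except the $i$-th.

\item \textbf{Polarization.} A form $f$ of degree $j$ corresponds to a symmetric tensor $T_f$ on $[n]^j$. If $f$ is $s$-sparse, then $T_f$ has at most $j!\,s$ nonzero entries. Restricting to the diagonal, and polarizing a product, give respectively
\[
\str(f)\le\prk(T_f)\le 2^j\,\str(f).
\]
\end{itemize}

\subsection{Basic tools}

\begin{fact}\label{fact:rank}
Let $f$ be a form of degree at most $\delta$ over an algebraically closed field.
\begin{enumerate}
\item[(a)] $\brk(f)\le2\,\str(f)$.
\item[(b)] There is a computable function $\kappa$ such that $\brk(f)<m$ implies $\str(f)\le\kappa(\delta,m)$.
\item[(c)] If the coefficients of $f$ lie in $\F[\tau]$ and $a\in\F$, then $\brk(f|_{\tau=a})\le\brk(f)$. The right side is taken over $\overline{\F(\tau)}$.
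\end{enumerate}
\end{fact}

Part (a) holds because $\nabla f$ vanishes wherever all the $a_i,b_i$ do. Part (b) is due to Ananyan and Hochster \cite[Theorem A]{AH20}, with an explicit bound by Kazhdan, Lampert and Polishchuk \cite{KLP24}. Part (c) is upper semicontinuity of dimension in a family of cones.

\begin{lemma}[Dependence]\label{lem:dep}
If forms $h_1,\dots,h_N$ over an algebraically closed field are algebraically dependent, then some combination $u$ of them has $\brk(u)<N$.
\end{lemma}
\begin{proof}
The Jacobian has rank less than $N$ at every point. So the variety of pairs $(\x,\lambda)\in\mathbb{A}^n\times\mathbb{P}^{N-1}$ with $\sum_i\lambda_i\nabla h_i(\x)=0$ has dimension at least $n$. Hence, for some $\lambda$, the zero set $X$ of $\sum_i\lambda_i\nabla h_i$ is nonempty and has codimension less than $N$.

Let $j$ be the largest degree of an $h_i$ with $\lambda_i\ne0$, and let $u=\sum_{\deg h_i=j}\lambda_ih_i$. If $j=1$ then $u=0$, because $X\neq\emptyset$. Otherwise $\nabla u$ vanishes on the asymptotic cone of $X$, which has the same dimension as $X$.
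\end{proof}

The next lemma is a special case of a theorem of Karam \cite{Kar22}. We include a short proof.

\begin{lemma}[Small witness]\label{lem:witness}
If $f$ has degree $j$ and $\brk(f)\ge m\ge2$, then $T_f$ has partition rank at least $m/2$ on some box whose sides are bounded in terms of $j,m$.
\end{lemma}
\begin{proof}
This is clear for $j=1$, so let $j\ge2$. By Bertini's theorem, $f\circ A$ defines a smooth hypersurface for a generic $n\times m$ matrix $A$. So the discriminant of $f\circ A$ is a nonzero polynomial in the entries of $A$. Its degree is at most $b=jm(j-1)^{m-1}$.

Pick one of its monomials. The discriminant stays nonzero when we set to zero all rows of $A$ outside the set $H$ of at most $b$ rows occurring in that monomial. Thus some $A$ supported on $H$ has $\brk(f\circ A)=m$. It follows that $f$ restricted to the variables in $H$ has strength at least $m/2$. Take the box $H^j$.
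\end{proof}

\noindent\textbf{Wronskian condensers.} Identify a vector of length $p$ with a polynomial $v(t)$ of degree less than $p$. Let $W_\theta$ be the linear map
\[
v\mapsto\big(v(\theta),v'(\theta),\dots,v^{(r-1)}(\theta)\big).
\]
Let $E$ be a subspace of dimension at most $e\le r$, over any field. The Wronskian of a basis of $E$ is nonzero and has degree at most $e(p-1)$. Therefore
\begin{equation}\label{eq:wr}
\text{the first $e$ rows of $W_\theta$ are injective on $E$, for some $\theta\in\{0,\dots,ep\}$.}
\end{equation}

For sparse vectors we first hash the coordinates, as in \cite{KS01}. Let $\pi_p:\F^n\to\F^p$ add up the coordinates that are congruent modulo $p$. Put $P=7+(r\Delta)^2\lceil\log_2n\rceil$, and define a family of integer $r\times n$ matrices
\[
\calC(\Delta):=\{W_\theta\,\pi_p\;:\;1\le p\le P,\ 0\le\theta\le rP\}.
\]
For bounded $r$ and $n\le s$ we have $|\calC(\Delta)|=O(\Delta^4\log^2s)$.

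\begin{lemma}[Sparse condenser]\label{lem:cond}
Let $E\subseteq\F^n$ be spanned by at most $e\le r$ vectors, each with at most $\Delta$ nonzero entries. Then the first $e$ rows of some $G\in\calC(\Delta)$ are injective on $E$.
\end{lemma}
\begin{proof}
At most $r\Delta$ coordinates occur in these vectors. The product of their pairwise distances is less than $2^P\le\mathrm{lcm}(1,\dots,P)$. So some $p\le P$ divides none of the distances, and $\pi_p$ is injective on $E$. Now use \eqref{eq:wr}.
\end{proof}

\section{Blackbox PIT for few sparse polynomials}

We prove Theorem~\ref{thm:core} in three steps. We find sparse generators of high rank, condense one such form, and then condense all of them at once.

\subsection{Small subalgebras with sparse generators}

\begin{lemma}[Sparse generators]\label{lem:gen}
Fix $B,\delta$ and a computable function $\eta$ with $\eta(N)\ge N$. There is a bounded $N_0$ with the following property. Let $\calD$ be spanned by a set of monomials of degree at most $\delta$ that is closed under taking divisors, and let $f_1,\dots,f_B\in\calD$. Then there are forms $g_1,\dots,g_N\in\calD$, with $N\le N_0$, such that
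\begin{enumerate}
\item every $f_i$ lies in $\F[g_1,\dots,g_N]$, and
\item every combination of $g_1,\dots,g_N$ has Birch rank at least $\eta(N)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The space $\calD$ is closed under shifts $\x\mapsto\x+v$ and under taking homogeneous parts. We maintain a list $\h=(h_1,\dots,h_N)$ of forms such that every $f_i\in\F[\h]$. Each form is marked \emph{good} or \emph{bad}, and good forms lie in $\calD$. We start with the homogeneous parts of the $f_i$ of positive degree, all marked good. We then apply the following moves as long as possible.

\smallskip\noindent\textbf{Move 1.} Suppose that some combination $u$ has $\brk(u)<\eta(N)$. By Fact~\ref{fact:rank}(b), $u$ is a polynomial in at most $2\kappa(\delta,\eta(N))$ forms of lower degree. Add these as bad forms, and delete one form that occurs in $u$.

\smallskip\noindent\textbf{Move 2.} Suppose that Move 1 does not apply and that there is a bad form. Let $h_1$ be a bad form of the largest degree, say $j$. By Lemma~\ref{lem:dep} the list is algebraically independent, so each $f_i$ is a unique polynomial in $\h$. If none of these polynomials involves $h_1$, delete $h_1$.

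Otherwise take an $f_i=C(\h)$ with $\partial_1C\ne0$. By independence there is a point $v$ with $(\partial_1C)(\h(v))\neq0$. Let $h_l^{(t)}$ denote the degree-$t$ part of $h_l(v+\x)$. Expanding $C$ around $\h(v)$, the degree-$j$ part of $f_i(v+\x)$ equals
\[
\sum_l(\partial_lC)(\h(v))\,h_l^{(j)}\;+\;\big(\text{a polynomial in the $h_l^{(t)}$ with $1\le t<j$}\big).
\]
This degree-$j$ part lies in $\calD$, and so does $h_l^{(j)}$ for every good $h_l$. For a bad $h_l$, the form $h_l^{(j)}$ is $h_l$ if $\deg h_l=j$, and is $0$ otherwise.

The coefficient of $h_1$ is nonzero, so we can solve for it. Thus $h_1$ is a polynomial in one form $g\in\calD$ of degree $j$, the other bad forms of degree $j$, and the $h_l^{(t)}$ with $t<j$. Delete $h_1$, add $g$ as a good form, and add these $h_l^{(t)}$ as bad forms.

\smallskip
Let $b_j$ and $a_j$ count the bad and good forms of degree $j$. Each move decreases $(b_\delta,a_\delta,\dots,b_1,a_1)$ lexicographically. It increases the length of the list by at most a computable function of that length. Sequences of vectors obeying these two rules form a finitely branching tree without infinite paths. This tree is finite and can be computed, so the final length is bounded. When no move applies, both conclusions hold.
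\end{proof}

\subsection{Condensing one sparse form}

Fix the order $j$ of the tensors. For a positive integer $b$, put $b^+:=b^j\,2^{b^j}$.

\begin{definition}[Locally simple tensors]\label{def:simple}
Let $W$ be a set of positions of a tensor $T$. We call $T$ \emph{$(\rho,b)$-simple off $W$} if, on every box with sides at most $b$, it agrees outside $W$ with some tensor of partition rank at most $\rho$. When $W=\emptyset$ we say that $T$ is \emph{$(\rho,b)$-simple}.
\end{definition}

The condition becomes weaker when $\rho$ or $W$ grows, or when $b$ shrinks. The approximating tensor may depend on the box, and we do not claim that a global one exists. One side of the box, however, can be made arbitrarily long.

\begin{lemma}[Long boxes]\label{lem:long}
Let $T$ be $(\rho,b^+)$-simple off $W$. Consider a box $I_i\times H'$ that is full in direction $i$ and has all other sides at most $b$. On this box, $T$ agrees outside $W$ with a tensor of partition rank at most $\rho$.
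\end{lemma}
\begin{proof}
Put $e=b^j\ge|H'|$. Each $x\in I_i$ has a slice $T_x\in\F^{H'}$ and a \emph{pattern} $\{h\in H':(x,h)\in W\}$. For each pattern $w$, consider the slices with this pattern, restricted to $H'\setminus w$. Choose at most $e$ of them that span the rest. In total we choose a set $H_i$ of at most $e2^e=b^+$ indices.

On $H_i\times H'$, let $X$ be a tensor of partition rank at most $\rho$ that agrees with $T$ outside $W$. If $x\notin H_i$ has pattern $w$, then $T_x=\sum_{x'}\lambda_{x'}T_{x'}$ on $H'\setminus w$, where the $x'\in H_i$ have the same pattern. Define $X_x:=\sum_{x'}\lambda_{x'}X_{x'}$. The extended tensor agrees with $T$ outside $W$. It is the image of $X$ under a linear map in direction $i$, so its partition rank is at most $\rho$.
\end{proof}

Now let $I_i=[n]$. For an $r\times n$ matrix $G$, write $GT$ for the result of applying $G$ in direction $i$. The lines of $T$ and of $GT$ in direction $i$ have the same index set, and we identify them.

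\begin{lemma}[One direction]\label{lem:step}
Let $\Lambda$ be a union of lines in direction $i$.
\begin{enumerate}
\item[(a)] If $T$ is $(\rho,b^+)$-simple off $\Lambda$, then $GT$ is $(\rho,b)$-simple off $\Lambda$, for every $G$.
\item[(b)] Suppose that $T$ is $(\rho,b^+)$-simple off $W$, and that every line in direction $i$ outside $\Lambda$ contains at most $\Delta$ positions of $W$. Suppose also that $T$ is not $(\rho+R,b)$-simple off $\Lambda$, and that $r\ge b^j$. Then $GT$ is not $(R,b^j)$-simple, for some $G\in\calC(\Delta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), apply $G$ to the tensor given by Lemma~\ref{lem:long}. That tensor agrees with $T$ on whole lines outside $\Lambda$, so its image agrees with $GT$ on those lines.

For (b), let $H_i\times H'$ be a box on which $(\rho+R,b)$-simplicity off $\Lambda$ fails. We work on $[n]\times H'$. By Lemma~\ref{lem:long}, $T=X+Y$ there, with $\prk(X)\le\rho$ and $Y$ supported on $W$.

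Let $E\subseteq\F^n$ be spanned by the lines of $Y$ outside $\Lambda$. These are at most $b^j$ vectors, each with at most $\Delta$ nonzero entries. By Lemma~\ref{lem:cond}, the matrix $G_0$ formed by the first $b^j$ rows of some $G\in\calC(\Delta)$ is injective on $E$. Choose a linear map $G_1$ such that $G_1G_0$ is the identity on $E$. The tensor
\[
(\mathrm{Id}-G_1G_0)X+G_1G_0T\;=\;X+G_1G_0Y
\]
agrees with $T$ outside $\Lambda$, so its partition rank exceeds $\rho+R$. From the left side, its partition rank is at most $\rho+\prk(G_0T)$. Hence $\prk(G_0T)>R$. Finally, $G_0T$ is the restriction of $GT$ to a box with sides at most $b^j$.
\end{proof}

The next lemma is the amortization. In it, $t$ directions remain to be condensed, and the set $M$ plays the role of the support. It is important that $R_t$ does not depend on $b$.

\begin{lemma}[Amortization]\label{lem:amort}
For $0\le t\le j$ there are computable functions $R_t(\rho)\ge\rho$ and $\beta_t(\rho,b)$ with the following property. Let $r\ge\beta_t(\rho,b)$, $q\ge2$ and $1\le L\le j$. Let $T$ be a tensor on $[r]^{j-t}\times[n]^t$, and let $M\subseteq[n]^t$ have size less than $q^L$. Assume that
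\begin{enumerate}
\item[(i)] $T$ is $(\rho,\beta_t(\rho,b))$-simple off $[r]^{j-t}\times M$, and
\item[(ii)] $T$ is not $(R_t(\rho),b)$-simple.
\end{enumerate}
Then there are integers $l_1,\dots,l_t\ge0$ with $\sum_i l_i<L$, and matrices $G_i\in\calC(q^{l_i+1})$, such that applying $G_1,\dots,G_t$ in the last $t$ directions of $T$ gives a tensor of partition rank more than $\rho$.
\end{lemma}
\begin{proof}
We induct on $t$. For $t=0$ take $R_0(\rho)=\rho$ and $\beta_0(\rho,b)=b$; then (ii) is enough.

\smallskip\noindent\textbf{The parameters.} Let $t\ge1$. Define
\begin{align*}
\rho_0&:=\rho, & \rho_{l+1}&:=\rho+R_{t-1}(\rho_l),\\
b_j&:=b, & b_l&:=\max\big\{\,b_{l+1}^+,\ \beta_{t-1}(\rho_l,b_{l+1}^{\,j})^+\big\},
\end{align*}
for $0\le l<j$. The $\rho_l$ are nondecreasing and the $b_l$ are decreasing. Put $R_t(\rho):=\rho_j$ and $\beta_t(\rho,b):=b_0$.

\smallskip\noindent\textbf{Choosing the scale.} We condense direction $j-t+1$. Let
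\[
M_l:=\big\{\mu\in[n]^{t-1}\;:\;(x,\mu)\in M\text{ for at least $q^l$ values of }x\big\}.
\]
Then $|M_l|<q^{L-l}$. Let $\Lambda_l:=[r]^{j-t}\times[n]\times M_l$, a union of lines in our direction. Consider the statements
\[
S_l:\qquad T\text{ is $(\rho_l,b_l)$-simple off }\Lambda_l .
\]
Statement $S_0$ holds by (i), since $\Lambda_0\supseteq[r]^{j-t}\times M$. Statement $S_L$ fails by (ii), since $\Lambda_L=\emptyset$, $\rho_L\le\rho_j$ and $b_L\ge b_j$. So there is an $l<L$ for which $S_l$ holds and $S_{l+1}$ fails.

\smallskip\noindent\textbf{Condensing.} Apply Lemma~\ref{lem:step}(b) with $W=[r]^{j-t}\times M$, $\Lambda=\Lambda_{l+1}$, $\Delta=q^{l+1}$ and side $b_{l+1}$. Its hypotheses follow from (i), from $r\ge b_0\ge b_{l+1}^+$, and from the failure of $S_{l+1}$. We get $G_1\in\calC(q^{l+1})$ such that
\[
G_1T\text{ is not }\big(R_{t-1}(\rho_l),\,b_{l+1}^{\,j}\big)\text{-simple}.
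\]
By $S_l$ and Lemma~\ref{lem:step}(a),
\[
G_1T\text{ is }\big(\rho_l,\,\beta_{t-1}(\rho_l,b_{l+1}^{\,j})\big)\text{-simple off }[r]^{j-t+1}\times M_l.
\]
These are hypotheses (ii) and (i) for $G_1T$, with $(t,\rho,b,M,L)$ replaced by $(t-1,\rho_l,b_{l+1}^{\,j},M_l,L-l)$. Induction gives $l_2,\dots,l_t$ with sum less than $L-l$, and a final tensor of partition rank more than $\rho_l\ge\rho$. Take $l_1=l$.
\end{proof}

\begin{theorem}[Rank condenser for sparse forms]\label{thm:cond}
For all $\delta,m$ there are computable integers $m'=m'(\delta,m)$ and $w$ with the following property. For all $n\le s$ one can construct, in time $O(s^{O(1)})$, a family $\calZ$ of $O(s^9)$ integer $n\times w$ matrices such that every $s$-sparse form $f$ of degree at most $\delta$ satisfies
\[
\brk(f)\ge m'\quad\Longrightarrow\quad\brk(f\circ A)\ge m\ \text{ for some }A\in\calZ .
\]
\end{theorem}
\begin{proof}
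It suffices to treat one degree $j\le\delta$, because we can take the union of the families and pad the matrices with zero columns.

Put $\rho=2^j\kappa(\delta,m)$ and $m'=2R_j(\rho)+2$. By Lemma~\ref{lem:witness}, there is a bounded $b$ such that $T_f$ is not $(R_j(\rho),b)$-simple whenever $\brk(f)\ge m'$. Put $r=\beta_j(\rho,b)$ and $q=\lceil(j!\,s)^{1/j}\rceil+1$. Let $\calZ$ consist of all matrices
\[
A=[\,G_1^{\mathsf T}\mid\dots\mid G_j^{\mathsf T}\,],\qquad G_i\in\calC(q^{l_i+1}),\quad l_i\ge0,\quad l_1+\dots+l_j<j .
\]
There are boundedly many sequences $(l_i)$, and each has $\sum_i(l_i+1)<2j$. Since $q^j=O(s)$,
\[
|\calZ|=O(q^{8j}\log^{2j}s)=O(s^9).
\]
The entries have $O(s^3)$ bits.

Let $M$ be the support of $T_f$, so that $|M|<q^j$. Outside $M$, the tensor $T_f$ agrees with the zero tensor. So Lemma~\ref{lem:amort} applies with $t=L=j$. It gives $A\in\calZ$ for which $T_{f\circ A}$ has partition rank more than $\rho$ on a box. Hence $\str(f\circ A)>\kappa(\delta,m)$, and Fact~\ref{fact:rank}(b) gives $\brk(f\circ A)\ge m$.
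\end{proof}

\subsection{From one form to all their combinations}

Different combinations of the generators may need different members of $\calZ$, and we cannot afford an independent seed for each generator. We use folding instead, as in the construction of subspace designs \cite{GK16}.

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Write $\kappa_N:=\kappa(\delta,N)$, and put $\eta(N):=\max\{N,\,m'(\delta,2N\kappa_N+1)\}$. Let $N_0$ be given by Lemma~\ref{lem:gen}. Let $\calZ$ be the union, over $N\le N_0$, of the families of Theorem~\ref{thm:cond} for $m=2N\kappa_N+1$ and sparsity $2^\delta Bs$, padded to a common width.

Interpolate a matrix $A(\tau)$ over $\Q[\tau]$, of degree $O(s^9)$, whose values at $\tau=1,\dots,|\calZ|$ are the members of $\calZ$. Define
\[
\widetilde A(\tau):=[\,A(\tau)\mid A(\tau+1)\mid\dots\mid A(\tau+N_0)\,].
\]
This matrix has boundedly many columns and does not depend on the input polynomial.

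Let $F=C(f_1,\dots,f_B)\neq0$. Let $\calD$ be spanned by all divisors of the monomials of the $f_i$. Every element of $\calD$ is $2^\delta Bs$-sparse. Take $g_1,\dots,g_N\in\calD$ from Lemma~\ref{lem:gen}, and put $\LL:=\overline{\F(\tau)}$.

\begin{claim}\label{cl:fold}
The forms $g_1\circ\widetilde A(\tau),\dots,g_N\circ\widetilde A(\tau)$ are algebraically independent over $\LL$.
\end{claim}

Suppose not. By Lemma~\ref{lem:dep} and Fact~\ref{fact:rank}(b), some combination $u$ of the $g_i$, with coefficients in $\LL$, has $\str(u\circ\widetilde A(\tau))\le\kappa_N$. In particular $\str(u\circ A(\tau+i))\le\kappa_N$ for $0\le i<N$.

Extend $\tau\mapsto\tau+1$ to an $\F$-automorphism $\sigma$ of $\LL$. Applying $\sigma$ to the coefficients of a form preserves its strength. Therefore
\[
\str\big((\sigma^{-i}u)\circ A(\tau)\big)\le\kappa_N\qquad(0\le i<N).
\]
Identify $u$ with its vector of coefficients, which has length at most $N$. The $\LL$-span $U$ of $u,\sigma^{-1}u,\dots,\sigma^{-(N-1)}u$ is then nonzero and stable under $\sigma^{-1}$. So the reduced echelon basis of $U$ is fixed by $\sigma$.

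The fixed field of $\sigma$ is $\F$. Indeed, the minimal polynomial over $\F(\tau)$ of a fixed element has periodic coefficients, and a periodic rational function is constant. Hence $U$ contains a combination $u_0$ with coefficients in $\F$. By subadditivity, $\str(u_0\circ A(\tau))\le N\kappa_N$.

Fact~\ref{fact:rank}(a),(c) now give $\brk(u_0\circ A)\le2N\kappa_N$ for every $A\in\calZ$. But $u_0\in\calD$ and $\brk(u_0)\ge\eta(N)$, which contradicts Theorem~\ref{thm:cond}. This proves Claim~\ref{cl:fold}.

\smallskip
Since $F$ is a nonzero polynomial in $g_1,\dots,g_N$, the claim shows that $F(\widetilde A(\tau)\z)\ne0$. This polynomial has degree at most $B\delta$ in each of the boundedly many variables $\z$, and degree $O(s^9)$ in $\tau$. So it is nonzero somewhere on an integer grid of size $O(s^9)$. The image of this grid under $(\tau,\z)\mapsto\widetilde A(\tau)\z$ is the hitting set. All interpolations and evaluations take time $O(s^{O(1)})$.
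\end{proof}

\section{Blackbox PIT for depth-4 circuits}

We use the following standard facts about valuations \cite{EP05}. Values lie in $\Q^\rho$, ordered lexicographically, and valuations are trivial on the field $K$ of constants.

\begin{itemize}
\item If $\nu(g_1),\dots,\nu(g_\rho)$ are linearly independent, then the $g_i$ are algebraically independent over $K$. Moreover, $\nu(P(\g))$ is the least value of $\sum_i\alpha_i\nu(g_i)$ over the exponent vectors $\alpha$ of $P$. Conversely, for algebraically independent $g_i$, this formula defines a valuation on $K(\g)$ with any prescribed linearly independent values.
\item A valuation extends to every algebraic extension. For an extension of degree $m$ it does so in at most $m$ ways.
\item (Newton polygon.) Over an algebraically closed valued field, if $\min_i\big(\nu(a_i)+i\mu\big)$ is attained twice, then $\sum_ia_iw^i$ has a root of value $\mu$.
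\end{itemize}

\subsection{Preserving the independence of products}

Let $\calG$ be a finite set of nonzero polynomials in $\F[\x][y_1,\dots,y_\rho]$, of degree at most $\delta$ in $\y$. Their coefficients with respect to $\y$ lie in $\F[\x]$. A \emph{$B$-expression} is a polynomial of degree at most $B$ in at most $B$ of these coefficients. Let $\phi:\F[\x]\to\F[\tau]$ be an $\F$-algebra homomorphism. Write $g'$ for the result of applying $\phi$ to the coefficients of $g$.

\begin{lemma}[Transfer]\label{lem:transfer}
There is a computable $B=B(\rho,\delta)$ with the following property. Suppose that $\phi$ maps every nonzero $B$-expression to a nonzero polynomial. Let $T_1,\dots,T_\rho$ be products of integer powers of elements of $\calG$. If they are algebraically independent over $K=\F(\x)$, then $T'_1,\dots,T'_\rho$ are algebraically independent over $K'=\F(\tau)$.
\end{lemma}
\begin{proof}
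We apply the hypothesis only to expressions of bounded size, and $B$ is a bound for all of them. To begin with, $g'\ne0$ for all $g\in\calG$, so the $T_i'$ are defined.

Give $T_i$ the $i$-th unit vector of $\Q^\rho$ as its value, and extend this to a valuation $\nu$ on $K(\y)$. The values of the elements of $\calG$ span $\Q^\rho$. So we can choose $\g=(g_1,\dots,g_\rho)$ in $\calG$ with linearly independent values.

The Jacobian determinant of $\g$ with respect to $\y$ is nonzero, and its coefficients are bounded expressions. Hence $\g'$ is algebraically independent over $K'$. Let $\nu_0$ be the valuation on $K'(\g')$ with $\nu_0(g'_i)=\nu(g_i)$. By B\'ezout's theorem, $[K'(\y):K'(\g')]\le\delta^\rho$. So the extensions of $\nu_0$ to $K'(\y)$ can be listed as $\nu_1,\dots,\nu_m$, with $m\le\delta^\rho$.

It suffices to find an $l$ such that $\nu_l(g')=\nu(g)$ for all $g\in\calG$. For then the $T'_i$ have linearly independent values under $\nu_l$. Suppose instead that for each $l$ there is an $h_l\in\calG$ with $\nu_l(h'_l)\ne\nu(h_l)$.

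\smallskip\noindent\textbf{One witness for all extensions.} Consider $h=\prod_ih_i^{e_i}$. For each $l$, the equation $\nu_l(h')=\nu(h)$ confines $(e_1,\dots,e_m)$ to a hyperplane. Since $m$ hyperplanes do not cover $\{0,\dots,m\}^m$, we can choose exponents $e_i\le m$ with
\begin{equation}\label{eq:witness}
\nu_l(h')\ne\nu(h)\qquad\text{for all }l .
\end{equation}
In particular, $h$ has bounded degree in $\y$.

\smallskip\noindent\textbf{The annihilator is preserved.} The relations among $(\g,h)$ over $K$ form a principal ideal, generated by an irreducible polynomial $P(u_1,\dots,u_\rho,w)$. Its degree $t$ is bounded. Indeed, the number of monomials of degree at most $t$ in $(\g,h)$ grows like $t^{\rho+1}$, while they lie in a space of dimension $O(t^\rho)$.

The relations of degree at most $t$ form the kernel of a matrix of bounded size whose entries are bounded expressions. This kernel is spanned by $P$. By Cramer's rule we may scale $P$ so that its coefficients are, up to sign, minors of the matrix.

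The map $\phi$ keeps every nonzero minor nonzero. Therefore $P'$ has the same monomials as $P$, and it spans the relations of degree at most $t$ among $(\g',h')$. So $P'$ is the irreducible generator of the ideal of these relations. By Gauss's lemma, $P'(\g',w)$ is irreducible over $K'(\g')$.

\smallskip\noindent\textbf{The contradiction.} Write $P=\sum_iP_i\,w^i$. Since $P_i$ and $P'_i$ have the same monomials, $\nu(P_i(\g))=\nu_0(P'_i(\g'))$. Since $P(\g,h)=0$, the minimum of $\nu(P_i(\g))+i\,\nu(h)$ is attained twice.

Extend $\nu_0$ to an algebraic closure $\Omega$ of $K'(\g')$. By the Newton polygon, $P'(\g',w)$ has a root in $\Omega$ of value $\nu(h)$. By irreducibility, some embedding $K'(\y)\to\Omega$ over $K'(\g')$ sends $h'$ to this root. Pulling back the valuation gives an extension $\nu_l$ with $\nu_l(h')=\nu(h)$. This contradicts \eqref{eq:witness}.
\end{proof}

\subsection{PIT for \texorpdfstring{$\SPSP{k}{\delta}$}{bounded top and bottom fanin}}

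Let $B$ be the maximum of $B(\rho,\delta)$ over $\rho\le k$. Take the hitting set of Theorem~\ref{thm:core} for $B$, $\delta$ and sparsity $2^\delta s$. Interpolate a curve $\gamma(\tau)\in\Q[\tau]^n$ of degree $O(s^9)$ through its points. Let $W_\theta$ be the $k\times n$ Wronskian condenser, and define the substitution
\[
\Phi_\theta:\ \x\longmapsto\gamma(\tau)+W_\theta^{\mathsf T}\y,\qquad \y=(y_1,\dots,y_k).
\]

\begin{theorem}[Faithful map]\label{thm:faithful}
Let $T_1,\dots,T_m$ be products of integer powers of nonzero $s$-sparse polynomials of degree at most $\delta$, in $n\le s$ variables. Suppose that their transcendence degree over $\F$ is at most $k$. Then for some $\theta\in\{0,\dots,kn\}$, the map $\Phi_\theta$ sends every factor to a nonzero polynomial and is injective on $\F[T_1,\dots,T_m]$.
\end{theorem}
\begin{proof}
Every factor $g$ has $g(\gamma(\tau))\ne0$, by the choice of $\gamma$. This gives the first assertion.

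Let $T_1,\dots,T_\rho$ be a transcendence basis. Their Jacobian has rank $\rho$ over $K=\F(\x)$. By \eqref{eq:wr}, there is a $\theta\le kn$ such that the first $\rho$ rows of $W_\theta$ are injective on its row space. Set $y_{\rho+1}=\dots=y_k=0$. The functions $T_i(\x+W_\theta^{\mathsf T}\y)$, for $i\le\rho$, then have a nonzero Jacobian determinant with respect to $y_1,\dots,y_\rho$. So they are algebraically independent over $K$.

Let $\calG$ consist of the polynomials $g(\x+W_\theta^{\mathsf T}\y)$, where $g$ ranges over the factors. Their coefficients with respect to $\y$ involve only divisors of monomials of $g$. So these coefficients are $2^\delta s$-sparse and have degree at most $\delta$. By Theorem~\ref{thm:core}, the map $\phi:\x\mapsto\gamma(\tau)$ keeps every nonzero $B$-expression nonzero. By Lemma~\ref{lem:transfer}, $\Phi_\theta(T_1),\dots,\Phi_\theta(T_\rho)$ are algebraically independent.

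Thus $\Phi_\theta$ maps the finitely generated domain $\F[T_1,\dots,T_m]$ onto a domain of the same transcendence degree. Its kernel is therefore zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $F=T_1+\dots+T_k\ne0$. Discard the zero gates, and assume that $T_k\ne0$. Apply Theorem~\ref{thm:faithful}, with $k-1$ in place of $k$, to the ratios $T_i/T_k$ for $i<k$. The function $F/T_k$ is a nonzero element of the algebra they generate. Hence $\Phi_\theta(F)\ne0$ for some $\theta\le kn$.

The polynomial $\Phi_\theta(F)$ has degree at most $d$ in each of $y_1,\dots,y_{k-1}$, and degree at most $d\deg\gamma$ in $\tau$. So the set
\[
\mathcal H:=\big\{\gamma(a)+W_\theta^{\mathsf T}v\;:\;0\le\theta\le kn,\ \ 0\le a\le d\deg\gamma,\ \ v\in\{0,\dots,d\}^{k-1}\big\},
\]
with $\theta$ and $a$ integers, contains a point where $F$ is nonzero. It has size $O(ns^9d^k)$, and each of its points is computed in time $O(s^{O(1)})$.
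\end{proof}

\subsection{Algorithm}

The test uses none of the decompositions that appear in its analysis. Given $n,s,d,k,\delta$ and blackbox access to $F$, it proceeds as follows.
\begin{enumerate}
\item Compute the bounded parameters from $k$ and $\delta$.
\item List the matrices of $\calZ$, and interpolate and fold them to get $\widetilde A(\tau)$.
\item Evaluate $\widetilde A(\tau)\z$ on the grid from the proof of Theorem~\ref{thm:core}, and interpolate $\gamma$ through the resulting points.
\item Evaluate $F$ on $\mathcal H$. Report $F=0$ if and only if all the values vanish.
\end{enumerate}

\section{Conclusion}

In characteristic zero, the exponent of blackbox PIT for $\SPSP{k}{\delta}$ circuits is at most $k+O(1)$, whatever the bottom fanin. The following questions remain.
\begin{enumerate}
\item Is there a hitting set of size $s^{O(k)}$ with no restriction on the bottom fanin? We have not been able to prove or refute this, even for $k=2$. Both Lemma~\ref{lem:gen} and Lemma~\ref{lem:amort} induct on the degree.
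\item Can $c(k,\delta)$ be reduced to $2^{\poly(\delta)}$ for fixed $k$? This would give polynomial time for $\delta$ up to a power of $\log s$.
\item Does Theorem~\ref{thm:core} hold without the bound on the degree of the $f_i$?
\item Can the factor $d^k$ be replaced by $d^{o(k)}$? This is of interest already for $\delta=1$.
\end{enumerate}

\end{document}
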